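\documentclass[12pt]{article}
\usepackage{latexsym,amsfonts,amsmath,amssymb}

\def\kkk{\null\hfill $\Box$\smallskip}
\def\KK{{\bf K}}
\def\WW{{\bf W}}
\def\EE{{\bf E}}
\def\Ex{\mathbb{E}}
\def\tr{{\rm tr}\,}
\def\vol{{\rm vol}\,}
\newcommand{\proof}{{\noindent\bf Proof:{\ \ }}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{con}[theorem]{Conjecture}

\title{On the X-ray number and the illumination number of convex bodies of constant width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every convex body of constant width in $\EE^4$ has X-ray number $4$ and that every convex body of constant width in $\EE^3$ has illumination number $4$. The second statement settles a well-known conjecture. We also lower the best known bounds on the X-ray number in dimensions $5$ and $6$, and we obtain the bound $1.18^d$ for both numbers in high dimensions.
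\end{abstract}

\section{Introduction}

The X-ray number, a notion due to P.~Soltan, is defined as follows. Let $\KK$ be a convex body in the Euclidean space $\EE^d$. A boundary point $x$ of $\KK$ is {\it illuminated} by the direction $u$ if the halfline from $x$ in direction $u$ meets the interior of $\KK$. It is {\it X-rayed} along the line spanned by $u$ if it is illuminated by $u$ or by $-u$. The {\it illumination number} $I(\KK)$ and the {\it X-ray number} $X(\KK)$ are the least numbers of directions and of lines, respectively, that serve all boundary points. One always has $I(\KK)\ge d+1$, $X(\KK)\ge d$ and $X(\KK)\le I(\KK)\le 2X(\KK)$.

The Illumination Conjecture asserts that $I(\KK)\le 2^d$, and the X-ray Conjecture of Bezdek and Zamfirescu asserts that $X(\KK)\le 3\cdot 2^{d-2}$. Both are known for convex bodies $\WW$ of constant width. Schramm \cite{schr} proved $I(\WW)\le(\sqrt{3/2}+o(1))^d$, with an explicit estimate covering $d\ge16$. Bezdek and Kiss \cite{bk} showed that $X(\WW)=3$ for $d=3$ and that $X(\WW)\le 6,16,32$ for $d=4,5,6$. Bondarenko, Prymak and Radchenko \cite{bpr} dealt with $7\le d\le15$ and replaced $16$ and $32$ by $15$ and $22$. In $\EE^3$ the known bound is $I(\WW)\le6$ (see Lassak \cite{la97}), while the conjectured value is $4$ (see \cite[Conjecture 3.3.5]{bmp} and \cite{abp}). On the other hand, $I(\WW)$ can grow exponentially with $d$, as shown in \cite{abp} and sharpened in \cite{gl}.

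The aim of this paper is to replace these bounds by exact values in the lowest open dimensions. We prove that $I(\WW)=4$ for $d=3$ (Theorem~\ref{three}), and that $X(\WW)=4$ for $d=4$, $X(\WW)\le12$ for $d=5$ and $X(\WW)\le21$ for $d=6$ (Theorem~\ref{main}). The lines of \cite{bk} and \cite{bpr} work for all bodies at once, whereas ours depend on the body. We place them either according to the contact points of the circumscribed ball or at random. In the random case the key fact is that the Gauss images of the vertices fill at most a $2^{1-d}$ fraction of the sphere. Contact points were used for Borsuk's problem by Lassak \cite{la82} and recently by Arman, Bondarenko, Prymak and Radchenko \cite{abpr}. The last section concerns high dimensions and what remains open.

Throughout, $\WW$ has constant width $1$. The {\it Gauss image} $N(x)$ of $x\in{\rm bd}\,\WW$ is the set of outer unit normals at $x$. It is compact and spherically convex, and it consists of the unit vectors $n$ with $x-n\in\WW$. In particular $n\cdot n'\ge\frac12$ for all $n,n'\in N(x)$. The direction $-u$ illuminates $x$ exactly when $u\cdot n>0$ for all $n\in N(x)$, and $x$ is X-rayed along $u$ exactly when $u^\perp\cap N(x)=\emptyset$.

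\section{The illumination number of three-dimensional convex bodies of constant width}

Let the circumscribed ball of $\WW\subset\EE^d$ have center $o$ and radius $R$. By Jung's theorem $R^2\le\frac d{2d+2}$. Call $s$ a {\it pole} if $\|s\|=R$ and $-s\in\WW$. Then $o$ is a convex combination of at most $d+1$ poles. Smooth points of $\WW$ are illuminated by every positively spanning set of directions. So we only consider singular points, and for these to exist we must have $R>\frac12$. Put
$$B=\Big\{w:\ \|w\|^2<\frac{4R^2}{4R^2-1}\Big\},\qquad C_s=\{w:\ R^2\|w\|^2-(w\cdot s)^2<1\}.$$
Thus $B$ is an open ball, and $C_s$ is an open circular cylinder with axis $s$.

\begin{lemma}\label{w}
Let $x$ be a singular boundary point of $\WW$ and $r=\|x\|$. Define $\alpha\in(0,\frac\pi2)$ and $w=w(x)$ by
$$\cos\alpha=\frac{1+r^2-R^2}{2r},\qquad w=\frac{x}{r\sin\alpha}.$$
Then $w\notin B$, and $-u$ illuminates $x$ whenever $\|u\|=1$ and $u\cdot w>1$. If $s$ is a pole and $w\cdot s\ge0$, then $w\notin C_s$. For $d=3$ this last conclusion holds already if $w\cdot s\ge-\frac13$.
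\end{lemma}

\proof For $n\in N(x)$ the inequality $\|x-n\|\le R$ reads $x\cdot n\ge r\cos\alpha$. So $N(x)$ lies in the cap of radius $\alpha$ about $x/r$. This shows that $\alpha$ is well defined and that $r\ge1-R$, and it proves the claim on $u$. As a function of $r\le R$, $\cos\alpha$ is decreasing. Hence $\cos\alpha\ge\frac1{2R}$, which means $w\notin B$.

Next, $\|x+s\|\le1$ gives $x\cdot s/r\le\cos\alpha-r=\sqrt{R^2-\sin^2\alpha}$, that is, $w\cdot s\le\sqrt{R^2\|w\|^2-1}$. This proves the claim on $C_s$. For $d=3$ we have in addition $R^2\|w\|^2-1\ge\frac{(1-2R^2)^2}{4R^2-1}\ge\frac18>\frac19$.
\kkk

\begin{theorem}\label{three}
If $\WW$ is a convex body of constant width in $\EE^3$, then $I(\WW)=4$.
\end{theorem}

\proof Take a unit vector $e$, regarded as vertical, positively spanning horizontal unit vectors $f_1,f_2,f_3$, and an angle $\tau\in(0,\frac\pi2)$. We try the four directions $-e$ and $e\sin\tau-f_i\cos\tau$. Call $x$, and also $w=w(x)$, {\it dark} if none of them illuminates $x$. By Lemma~\ref{w}, a dark $w$ of height $z=w\cdot e$ satisfies
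$$z\le1,\qquad w\cdot f_i\le k(z):=\frac{1+z\sin\tau}{\cos\tau}\quad(i=1,2,3).$$
In $\EE^3$ we can write $C_s=\{w:\|w\times s\|<1\}$.

{\it Step 1: small circumradius.} Suppose $R^2\le\frac3{10}$. Let $e=-s/R$ for a pole $s$, let the $f_i$ enclose angles of $120^\circ$, and choose $\tau$ with $k(1)=\frac{11}{10}$, so that $k(-1)=\frac{10}{11}$. A dark $w$ is within distance $2k(z)$ of the vertical axis. If $|z|\le1$, then $\|w\|^2\le5.84<6$, so $w\in B$. If $z<-1$, then $w\cdot s>0$ and $\|w\times s\|\le\frac{20}{11}R<1$. Both contradict Lemma~\ref{w}. From now on $\frac3{10}<R^2\le\frac38$.

{\it Step 2: a triangle of poles} (compare the choice of a facet in \cite{abpr}). Write $o=\sum_{i=1}^4\lambda_is_i$ as a convex combination of poles, with $\lambda_4$ the smallest weight. If $\lambda_4=0$, take $s_4=s_3$. With the weights $\lambda_i/(1-\lambda_4)$, the points $s_1,s_2,s_3$ have variance
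$$R^2-\frac{\lambda_4^2R^2}{(1-\lambda_4)^2}\ge\frac89R^2>\frac14.$$
So they lie in no ball of radius $\frac12$. Hence they form an acute triangle, and its circumradius $\rho$ satisfies $\frac89R^2\le\rho^2\le\frac13$.

Choose $e$ so that this triangle is horizontal, at height $h\ge0$. Then $R^2=\rho^2+h^2$ and $8h^2\le\rho^2$, and $s_4$ has height $-z_4$ with $z_4\ge3h$. Let the $f_i$ bisect the three angles between the horizontal projections of $s_1,s_2,s_3$. Put $b=\sqrt{\rho^2-1/4}$ and $m=\rho^2/b^2$. Then
$$\tfrac1{60}\le b^2\le\tfrac1{12},\qquad 4\le m\le16,\qquad h^2\le\tfrac1{24},\qquad \frac{h^2}{b^2}\le\frac m8,\qquad \frac{4R^2}{4R^2-1}\ge\frac{9m}{m+8}.$$
We shall try two systems of directions. The first has $\sin\tau=\frac8{17}$. In the second, $e$ is replaced by $-e$ and $\sin\tau=\frac5{13}$. Let $\eta=h$ for the first system and $\eta=-h$ for the second.

Let $w$ be dark. Its horizontal projection lies between that of some $s=s_j$, $j\le3$, and an adjacent bisector $f_i$. These two enclose an angle of at most $\arcsin\frac1{2\rho}$. Turning $f_i$ away from $s$ until this angle is attained does not increase $w\cdot f_i$. So in suitable orthonormal coordinates, the third being the height, we have $s=(b,\frac12,\eta)$ and $w$ lies in the tetrahedron
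$$0\le w_2\le\frac{w_1}{2b},\qquad w_1\le k(w_3),\qquad w_3\le1.$$
Its section at height $z$ has the vertices $G_z=(0,0,z)$, $F_z=(k,0,z)$ and $E_z=(k,\frac k{2b},z)$, where $k=k(z)$. We have
$$\|G_z\|\le\|F_z\|\le\|E_z\|=\sqrt{z^2+mk^2},\qquad \|E_z\times s\|=\rho\Big|z-\frac{k\eta}b\Big|.$$
The horizontal part of $w$ has length $\xi\le\sqrt m\,w_1$. Therefore, if $w_3<0$,
\begin{equation}\label{face}
|w_3|\sin\tau+\frac{\xi\cos\tau}{\sqrt m}\le1.
\end{equation}

We use the following observation twice.

\smallskip
\noindent $(*)$ {\it Let $z<0$. Suppose that $E_1\in C_s$, and that $B\cap C_s$ contains $E_z$ and a point $M$ of the edge $F_1E_1$. Then the frustum between the heights $z$ and $1$ lies in $B\cup C_s$.}
\smallskip

\noindent Indeed, the corner ${\rm conv}\{E_1,M,E_z,G_1\}$ lies in $C_s$. The rest of the frustum is ${\rm conv}\{M,F_1,G_1,E_z,F_z,G_z\}$, which lies in $B$.

{\it Step 3: the first system.} Here $k(1)=\frac53$, $k(-\frac98)=\frac8{15}$ and $k(-\frac32)=\frac13$. Both $\|E_{-9/8}\|^2=\frac{81}{64}+\frac{64}{225}m$ and $\|E_{-3/2}\|^2=\frac94+\frac m9$ are less than $\frac{9m}{m+8}$. By concavity it suffices to check this at $m=4$ and $m=16$. So the part of the tetrahedron between these two heights lies in $B$.

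We claim that the frustum between the heights $-\frac98$ and $1$ lies in $B\cup C_s$. We have $\|E_1\times s\|=\rho|1-\frac{5h}{3b}|<1$ and
$$\|E_{-9/8}\times s\|\le\rho\Big(\frac98+\frac8{15}\sqrt{\frac m8}\Big)<1.$$
For the last inequality use $\rho^2\le\frac13$ if $m\le9$, and $\rho^2\le\frac9{32}$ if $m\ge9$. The points $G_1,G_{-9/8},F_{-9/8}$ have norm less than $1/R$, so they belong to $C_s$. Moreover,
$$\|F_1\times s\|^2=\frac{17}{18}+\Big(b-\frac{5h}3\Big)^2.$$
If this is less than $1$, then the whole frustum lies in $C_s$. Otherwise, since $\frac{5h}3-b<0.22$, we have $b-\frac{5h}3\ge\frac1{\sqrt{18}}$. This forces $b>0.235$, $h<0.032$ and $R^2<0.335$. Then $M=(\frac53,\frac13,1)$ belongs to $B$, and
$$\|M\times s\|^2\le\tfrac{35}9R^2-\big(\tfrac{5b}3+\tfrac16\big)^2<1.$$
So $(*)$ applies, and the claim follows.

On this frustum $w\cdot s\ge-\frac98h>-\frac13$. Hence, by Lemma~\ref{w}, a dark $w$ has $w_3<-\frac32$.

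Assume that such a $w$ exists, since otherwise we are done. As $w\notin B$, the apex $(0,0,-\frac{17}8)$ is not in $B$, which means $R^2\ge\frac{289}{900}$. Consequently $m<9$ and
\begin{equation}\label{slope}
T:=\frac{\xi}{|w_3|}\le\frac{2\sqrt m}9<\frac23.
\end{equation}

{\it Step 4: the fourth pole.} Let $\rho_4=\sqrt{R^2-z_4^2}$, and suppose that $\rho_4<\frac8{17}$. Then $z_4^2>\frac{289}{900}-\frac{64}{289}$, so $z_4>\frac23\rho_4$. Thus the angles that $w$ and $s_4$ make with $-e$ add up to less than $\frac\pi2$. It follows that $w\cdot s_4>0$ and $\|w\times s_4\|\le|w_3|(\rho_4+Tz_4)$.

From $z_4\ge3h$ we get $\rho_4^2+\frac89z_4^2\le\rho^2$. By the Cauchy--Schwarz inequality,
$$\rho_4+\frac23z_4\le\sqrt{\frac32}\,\rho<\frac8{17}+\frac{10}{17\sqrt m}.$$
The last inequality holds at $m=4$ and $m=9$. It holds in between because $\rho=\frac12(1-1/m)^{-1/2}$ is convex in $1/\sqrt m$. So the inequality $\rho_4+Tz_4<\frac8{17}+\frac{15T}{17\sqrt m}$ holds at $T=0$ and at $T=\frac23$, and hence for our $T$. Now (\ref{face}) gives $w\in C_{s_4}$, a contradiction.

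Therefore $9h^2\le z_4^2\le R^2-\frac{64}{289}$. Together with $\rho^2\le\frac13$ and $R^2\ge\frac{289}{900}$, this yields
\begin{equation}\label{range}
h^2<0.014,\qquad R^2<0.3474,\qquad b^2>0.06,\qquad \frac1{\sqrt m}>0.44.
\end{equation}

{\it Step 5: the second system.} Here $k(1)=\frac32$ and $k(-\frac85)=\frac5{12}$. Let $M=(\frac32,\frac12,1)$. By (\ref{range}), $\|E_{-8/5}\|^2<\|M\|^2=\frac72<\frac{4R^2}{4R^2-1}$, and
$$\|E_{-8/5}\times s\|\le\tfrac85\rho<1,\qquad \|E_1\times s\|=\rho\Big(1+\frac{3h}{2b}\Big)<1,$$
$$\|M\times s\|^2=\tfrac72R^2-\big(\tfrac{3b}2+\tfrac14-h\big)^2<0.97.$$
Also $w\cdot s\ge-h>-\frac13$ on the frustum between the heights $-\frac85$ and $1$. By $(*)$ and Lemma~\ref{w}, a dark $w$ has $w_3<-\frac85$, and so $\xi/|w_3|<0.6$. By (\ref{slope}) and (\ref{range}), this bound holds for the first system as well.

{\it Step 6: the two systems cannot both fail.} Let $x$ be dark for one of the systems. Denote its height in that system by $-\zeta$, and the length of its horizontal part by $\ell$. Then $\ell<0.6\zeta$ and $\zeta\ge(1-R)/\sqrt{1.36}>0.35$.

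Put $c=0.44\cos\tau$. By (\ref{face}), $r\sin\alpha\ge\zeta\sin\tau+c\ell$. Hence
$$\frac{1+\zeta^2+\ell^2-R^2}2=r\cos\alpha\le\sqrt{\zeta^2+\ell^2-(\zeta\sin\tau+c\ell)^2}
\le\zeta\cos\tau+\frac{(1-c^2)\ell^2-2c\zeta\ell\sin\tau}{2\zeta\cos\tau}.$$
Rearranging, we get
$$(\zeta-\cos\tau)^2+\sin^2\tau-R^2\le\ell\Big[\frac\ell\zeta\Big(\frac{1-c^2}{\cos\tau}-\zeta\Big)-0.88\sin\tau\Big].$$
The bracket is at most $0.368-0.414<0$ for the first system, and at most $0.333-0.338<0$ for the second. Thus $\zeta\ge\cos\tau-\sqrt{R^2-\sin^2\tau}$. By (\ref{range}) this exceeds $0.527$ for the first system and $0.476$ for the second.

The two systems have opposite vertical directions. If both had dark points, then the vertical width of $\WW$ would exceed $1$. So one of them illuminates $\WW$.
\kkk

\section{The X-ray number of convex bodies of constant width in dimensions $4$, $5$ and $6$}

We write $|\cdot|$ for the $(d-1)$-dimensional measure on $S^{d-1}$.

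\begin{lemma}\label{area}
We have $\sum_{x\in{\rm bd}\,\WW}|N(x)|\le2^{1-d}|S^{d-1}|$.
\end{lemma}

\proof The set $x-N(x)$ is congruent to $N(x)$ and lies on ${\rm bd}\,\WW$. A point common to two such sets has two different normals, and singular points form a null set. So the sum is at most the surface area of $\WW$. By Cauchy's formula and the isodiametric inequality, this is at most the surface area of a ball of diameter $1$.
\kkk

For a Gauss image $N$, let $c\in N$ and $\beta$ be the center and the radius of the smallest cap containing $N$, and put $\gamma=\sin^2\beta$. If $u$ is a unit vector and $u^\perp$ meets $N$, then
\begin{equation}\label{cap}
(u\cdot c)^2\le\gamma.
\end{equation}

\begin{lemma}\label{simplex}
We have $\gamma\le\frac{d-1}{2d}$. If $y:=(d-1)\gamma-\frac{d-2}2>0$, then $N$ contains $d$ points $c\cos\beta+z_i$, with $z_i\perp c$ and $\|z_i\|^2=\gamma$, such that ${\rm conv}\{z_i\}$ contains $o$ and has $(d-1)$-volume at least
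$$\frac{d^{d/2}}{(d-1)!}\Big(\frac12-\gamma\Big)^{(d-2)/2}\sqrt y.$$
\end{lemma}

\proof We may assume $\gamma>0$. Choose at most $d$ points of $N$ on the boundary of the cap, and weights $\lambda_i$, with $\sum\lambda_iz_i=o$. The operator $\Phi=\sum\lambda_iz_iz_i^T$ on $c^\perp$ has trace $\gamma$. Following \cite{abpr}, for a unit eigenvector $v$ with eigenvalue $\phi$ we compute
$$0\le\sum_{i,j}\lambda_i\lambda_j(1-\|z_i-z_j\|^2)(v\cdot z_i-v\cdot z_j)^2=4\phi\Big(\frac12-\gamma-\phi\Big).$$
So all $d-1$ eigenvalues lie in $[y,\frac12-\gamma]$. This gives the bound on $\gamma$. If $y>0$, it also gives $\det\Phi\ge y(\frac12-\gamma)^{d-2}$. The volume in question equals $\frac1{(d-1)!}\sqrt{\det\Phi/\prod\lambda_i}$, and $\prod\lambda_i\le d^{-d}$.
\kkk

Now let $d=4$, and let $u_1,\dots,u_4$ be a uniformly random orthonormal basis. We say that the basis {\it fails at} $N$ if every $u_i^\perp$ meets $N$.

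\begin{lemma}\label{solid}
If $N$ is a Gauss image with $|N|>0$, then the basis fails at $N$ with probability at most $0.4\,|N|$.
\end{lemma}

\proof Let $p$ be this probability. By (\ref{cap}) and Lemma~\ref{simplex} we may assume $\frac14\le\gamma\le\frac38$.

First, we condition on the plane $P={\rm span}\{u_1,u_2\}$. The squared length $t$ of the projection of $c$ to $P$ is uniform on $[0,1]$. Let $\varphi(t)\in[0,\frac\pi2]$ be the angle whose sine is $\frac{2\gamma}t-1$, truncated to $[0,1]$. Given $P$, the pair $u_1,u_2$ satisfies (\ref{cap}) with probability $\frac2\pi\varphi(t)$, and the pair $u_3,u_4$ is independent of it. So the conditional probability of failure is at most
$$g(t)=\frac4{\pi^2}\varphi(t)\varphi(1-t).$$

Second, we consider the convex body $K=\{z\in c^\perp:(c+z)/\|c+z\|\in N\}$. It contains $o$ and lies in the ball of radius $\tan\beta$. For a convex body $K'\subset K$ on which $\|z\|^2$ has mean value at most $a$, Jensen's inequality gives
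\begin{equation}\label{jensen}
|N|=\int_K\frac{dz}{(1+\|z\|^2)^2}\ge\frac{\vol K'}{(1+a)^2}.
\end{equation}

{\it Case 1: $\gamma\ge\frac{27}{80}$.} Put $\varepsilon=4\gamma-1\le\frac12$. The function $g$ vanishes unless $t=\frac12(1+\varepsilon v)$ with $|v|\le1$. The smaller of $\varphi(t)$ and $\varphi(1-t)$ is at most $\frac\pi6$. Hence
$$g(t)\le\frac23\sin\varphi(t)\sin\varphi(1-t)\le\frac23\,\frac{\varepsilon^2(1-v^2)}{1-\varepsilon^2v^2}\le\frac23\varepsilon^2(1-v^2)\Big(1+\frac{v^2}3\Big).$$
Integrating, we get $p\le\frac{64}{135}(4\gamma-1)^3$.

Let $K'$ be the tetrahedron with the vertices $z_i/\cos\beta$ from Lemma~\ref{simplex}. The weights there are at most $\frac12$, so $\|\sum z_i\|=\|\sum(1-2\lambda_i)z_i\|\le2\sin\beta$. Thus the mean value of $\|z\|^2$ on $K'$ is
$$\frac{\sum\|z_i\|^2+\|\sum z_i\|^2}{20\cos^2\beta}\le\frac25\tan^2\beta.$$
Since $\frac12\le\tan^2\beta\le\frac35$, (\ref{jensen}) and Lemma~\ref{simplex} give
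$$|N|\ge\frac83\Big(\frac12-\gamma\Big)\sqrt{3\gamma-1}\,\frac{(1+\tan^2\beta)^{3/2}}{(1+\frac25\tan^2\beta)^2}\ge3.4\Big(\frac12-\gamma\Big)\sqrt{3\gamma-1}.$$
Our bound for $p$ is convex in $\gamma$, and our bound for $0.4|N|$ is concave. At the endpoints $\gamma=\frac{27}{80}$ and $\gamma=\frac38$ they compare as $0.0204<0.0247$ and $0.0593<0.0601$. This settles Case~1.

{\it Case 2: $\gamma\le\frac{27}{80}$.} We first show that
\begin{equation}\label{g}
g(t)\le0.054\quad\hbox{for all }t.
\end{equation}
We may assume $g(t)>0$. Write $\tan\frac{\varphi(t)}2=\frac{1-k_1}{1+k_1}$ and $\tan\frac{\varphi(1-t)}2=\frac{1-k_2}{1+k_2}$. Then
$$k_1^2=\frac{1-\sin\varphi(t)}{1+\sin\varphi(t)}\ge\frac t\gamma-1,$$
and similarly for $k_2$. So $k_1^2+k_2^2\ge\frac{26}{27}$. Decreasing the $k_j$ increases both tangents, so we may assume equality.

The product of the tangents is $\frac{1-Y}{1+Y}$, where $Y=\frac{k_1+k_2}{1+k_1k_2}$. With $q=k_1k_2\in[0,\frac{13}{27}]$ we have $\frac{26}{27}+2q\ge0.877(1+q)^2$, by convexity and a check at the endpoints. Thus $Y^2\ge0.877$. Now $\varphi\le2\tan\frac\varphi2$ gives (\ref{g}).

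Next, we enclose $K$ in an ellipsoid. Among all probability measures on $K$ choose one that maximizes $\nu=\tr S$, where $S$ is the square root of the covariance matrix. Let $z_0$ be its mean, and let $\sigma_1\ge\sigma_2\ge\sigma_3$ be the eigenvalues of $S$. Then $\|z_0\|^2+\sum\sigma_k^2\le\tan^2\beta$.

We have $\sigma_3>0$. Otherwise, mixing in the uniform measure on $K$ with a small weight $\theta$ would gain order $\sqrt\theta$ and lose only order $\theta$. Differentiating in the direction of a point mass gives
$$(z-z_0)^TS^{-1}(z-z_0)\le\nu\qquad(z\in K).$$
If $u\perp c+z$ with $z\in K$, it follows that $(u\cdot(c+z_0))^2=(u\cdot(z-z_0))^2\le\nu\,u^TSu$, where we set $Sc=o$. So the quadratic form
$$Q=(c+z_0)(c+z_0)^T-\nu S$$
is nonpositive on every vector of a basis that fails at $N$. Its trace is $-\delta$, where $\delta=\nu^2-1-\|z_0\|^2$. We may therefore assume $\delta\ge0$, and failure requires
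\begin{equation}\label{window}
-\delta\le\tr(Q|_P)\le0.
\end{equation}

To estimate the probability of (\ref{window}), identify $\EE^4$ with the quaternions so that $c=1$ and $i,j,k$ are eigenvectors of $S$. Let $a,b$ be independent uniform unit imaginary quaternions. The plane $\{q:aq=qb\}$ is uniformly distributed, so we may take it for $P$. The projection of any $q$ to $P$ has squared length $\frac12(\|q\|^2+a\cdot(qb\bar q))$. Consequently
$$\tr(Q|_P)=\tfrac12(-\delta+a\cdot Ab),\qquad Ab=(1+z_0)b(1-z_0)-\nu(2Sb-\nu b).$$
Given $b$, the number $a\cdot Ab$ is uniform on $[-\|Ab\|,\|Ab\|]$. So (\ref{window}) has conditional probability at most $\delta/\|Ab\|$. Now
$$\|Ab\|\ge b\cdot Ab=1-\|z_0\|^2+2(z_0\cdot b)^2+\nu^2-2\nu\,b^TSb.$$
As a quadratic form in the unit vector $b$, the right side has trace $4+\delta\ge4$. Its eigenvalues are at least $1-\|z_0\|^2-\sigma_1^2\ge\frac25$. By convexity, the probability of (\ref{window}) is at most
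$$\delta\int_0^1\frac{dv}{\frac25+\frac{14}5v^2}\le1.143\,\delta.$$

It remains to bound $\delta$ by the volume of $K$. By Barthe's theorem \cite{ba}, among the convex bodies whose circumscribed ellipsoid of least volume is a ball of given radius, the inscribed regular simplex has the least volume. Thus, if this ellipsoid of $K$ has the semiaxes $a_1,a_2,a_3$, then $\vol K\ge\frac8{9\sqrt3}a_1a_2a_3$. Every measure on this ellipsoid satisfies $3\sqrt3\,\sigma_1\sigma_2\sigma_3\le a_1a_2a_3$, by the inequality of arithmetic and geometric means. So $\vol K\ge\frac83\sigma_1\sigma_2\sigma_3$.

Schur's inequality for three nonnegative numbers reads $9\sigma_1\sigma_2\sigma_3\ge\nu(\nu^2-2\sum\sigma_k^2)$. As $\nu\ge1$, we obtain
$$\delta\le\nu^2-1\le\frac{27}8\vol K+2\tan^2\beta-1=\frac{27}8\vol K+\frac{3\gamma-1}{\cos^2\beta}.$$
If the last term is positive, then Lemma~\ref{simplex} bounds it by
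$$\frac{3\cos\beta\,\sqrt{3\gamma-1}}{8(\frac12-\gamma)}\vol K\le0.22\,\vol K.$$
Hence $\delta\le3.6\,\vol K$.

Finally, $K$ is star-shaped about $o$. So (\ref{jensen}) applies with $K'=K$ and $a=\frac35\tan^2\beta\le\frac35\cdot\frac{27}{53}$, giving $|N|\ge0.586\,\vol K$. Altogether
$$p\le0.054\cdot1.143\cdot3.6\,\vol K<0.4\,|N|.$$
\kkk

There may be uncountably many Gauss images of measure zero, so they need a separate argument.

\begin{lemma}\label{flat}
With probability $1$, the basis fails at no Gauss image $N$ with $|N|=0$.
\end{lemma}

\proof Suppose that it fails at such an $N=N(x)$. Then $N$ lies in a $3$-dimensional subspace $H$, and so $\gamma\le\frac13$. The projections $f_i$ of the $u_i$ to $H$ satisfy $\sum f_if_i^T={\rm Id}_H$ and $(f_i\cdot c)^2\le\gamma\|f_i\|^2$. Summing gives $1\le3\gamma$, so equality holds throughout.

By the equality case of Jung's theorem in the plane, $N$ meets the boundary of its smallest cap in exactly three points, at mutual distances $1$. They have the form $(v_j+v_k)/\sqrt2$ for an orthonormal basis $v_1,v_2,v_3$ of $H$. For $f_i\ne o$ the great circle $f_i^\perp\cap H\cap S^3$ is tangent to the cap at one of these points. So $f_i$ is parallel to some $v_j$. At least two of the $v_j$ are parallel to just one $f_i$, which must then be a unit vector. After renumbering and changing signs, $u_1=v_1$ and $u_2=v_2$.

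Identify $P={\rm span}\{u_1,u_2\}$ with the complex plane, and put $\zeta=(u_1+u_2)/\sqrt2$. The point $x$ and the three points $x-(v_j+v_k)/\sqrt2$ of $\WW$ can be written, in $P\oplus P^\perp$, as
$$x_k=x'+\Big(\frac{i^k\zeta}2,\ \frac{(-1)^kv_3}{\sqrt8}\Big),\qquad k=0,1,2,3.$$
Suppose that $\WW$ contains a second such quadruple $\tilde x_k$ for the same $P$, with $e^{i\psi}\zeta$ and $\tilde v_3$ in place of $\zeta$ and $v_3$. Averaging $\|x_k-\tilde x_{k+l}\|^2\le1$ over $k$ gives
$$\tfrac14|1-i^le^{i\psi}|^2+\tfrac18\|v_3-(-1)^l\tilde v_3\|^2\le1.$$
Adding these inequalities for two consecutive values of $l$, in all four ways, yields $|\cos\psi|+|\sin\psi|\le1$. So $\psi$ is a multiple of $\frac\pi2$. Thus $P$ determines the pair of lines spanned by $u_1$ and $u_2$, and the event has probability $0$.
\kkk

\begin{theorem}\label{main}
Let $\WW$ be a convex body of constant width in $\EE^d$. If $d=4$, then $X(\WW)=4$, and the four lines can be chosen pairwise orthogonal. If $d=5$, then $X(\WW)\le12$. If $d=6$, then $X(\WW)\le21$.
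\end{theorem}

\proof Let $d=4$. By Lemmas~\ref{area}, \ref{solid} and \ref{flat}, a random orthonormal basis fails at some Gauss image with probability at most $0.4\cdot\frac{2\pi^2}8=\frac{\pi^2}{10}<1$. Any basis that fails nowhere X-rays $\WW$.

For $d=5$ we use, as in \cite{bk}, a splitting $\EE^5=\EE^3\oplus\EE^2$, but we rotate it at random. Take the six main diagonals of a regular icosahedron in $\EE^3$, and six lines at consecutive angles of $30^\circ$ in $\EE^2$. Fix a Gauss image $N$. Let $t$ be the squared length of the projection of $c$ to $\EE^3$. Let $\theta_1$ and $\theta_2$ be the angles between the two projections of $c$ and the nearest lines in the respective factors. Then $t$ has density $\frac32\sqrt t$ and is independent of $(\theta_1,\theta_2)$. Moreover,
$$\cos^{-2}\theta_1\le15-6\sqrt5<1.584,\qquad \cos^{-2}\theta_2\le8-4\sqrt3<1.072,$$
and the sum of these bounds is less than $\frac83$.

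If all twelve lines fail at $N$, then (\ref{cap}) gives
$$1-\gamma\cos^{-2}\theta_2\le t\le\gamma\cos^{-2}\theta_1.$$
This forces $y=4\gamma-\frac32>0$, and it confines $t$ to an interval of length at most $\frac23y$. As $\gamma\le\frac25$, it also forces $\theta_1>33^\circ$. The twelve caps of radius $\frac12\arctan2<32^\circ$ about the vertices of the icosahedron do not overlap, and they leave less than $0.104$ of $S^2$ uncovered. Since $y\le\frac1{10}$, the probability of failure at $N$ is at most $0.104\,y\le0.033\sqrt y$.

On the other hand, the orthogonal projection of $N$ to $c^\perp$ contains the simplex of Lemma~\ref{simplex}. So $|N|\ge0.073\sqrt y$. By Lemma~\ref{area}, the total probability of failure is at most $\frac{33}{73}\cdot\frac{\pi^2}6<1$.

For $d=6$ we modify the $22$ lines of \cite{bpr}. Since $o$ is a convex combination of at most seven poles, there are poles $s,s'$ with $s\cdot s'\le-R^2/6$. Choose orthonormal coordinates with $e_6$ in the direction of $s-s'$. The angles between $e_6$ and $s$, and between $-e_6$ and $s'$, are less than $41^\circ$. Put $L=2.63$ and $\kappa=\sqrt{L^2-5}$. Take the lines spanned by $e_1,\dots,e_5$, and by the sixteen vectors $(\varepsilon_1,\dots,\varepsilon_5,\kappa)$ with $\varepsilon_i=\pm1$ and $\prod\varepsilon_i=1$.

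Suppose that $x$ is not X-rayed, and let $w=w(x)$. Let $y_1\ge\dots\ge y_5$ be the absolute values of $w_1,\dots,w_5$, and let $t=|w_6|$. Lemma~\ref{w} gives
$$1\ge y_1\ge\dots\ge y_5\ge0,\qquad t\ge0,\qquad y_1+y_2+y_3+y_4+|y_5-\kappa t|\le L.$$
The vertices of this polytope are of three kinds.
\begin{itemize}
\item Those with $t=0$. They have squared norm at most $2+(L-2)^2<2.4$.
\item Those with $y_5=\kappa t>0$. For some $k\le2$, the first $k$ of the $y_i$ equal $1$ and the others equal $\frac{L-k}{4-k}$. The squared norms are less than $2.39$.
\item Those with $k\le2$ of the $y_i$ equal to $1$, the others equal to $0$, and $\kappa t=L-k$. For $k=1,2$ the squared norms are less than $2.39$. For $k=0$ we have $t=L/\kappa<1.9$.
\end{itemize}
Let $B_0$ be the open ball of radius $\sqrt{2.4}$ about $o$. As $R^2\le\frac37$, we have $B_0\subset B$, so $w\notin B_0$. By symmetry we may assume $w_6\ge0$, and then $w\in{\rm conv}(B_0\cup\{1.9e_6\})$. Hence $w$ lies in the convex hull of $1.9e_6$ and the cap of ${\rm bd}\,B_0$ visible from that point. This cap has angular radius less than $36^\circ$. Since
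$$\tfrac37\cdot2.4\,\sin^277^\circ<1\qquad\hbox{and}\qquad\tfrac37\cdot1.9^2\sin^241^\circ<1,$$
both the cap and the point $1.9e_6$ lie in the convex set $\{v\in C_s:v\cdot s\ge0\}$. So does $w$, which contradicts Lemma~\ref{w}.
\kkk

Theorem~\ref{main} also improves the bounds $12$, $30$ and $44$ on the illumination number that follow from \cite{bk} and \cite{bpr}.

\begin{cor}
A convex body of constant width in $\EE^4$, $\EE^5$ or $\EE^6$ can be illuminated by $8$, $24$ or $42$ directions, respectively.
\end{cor}

\section{Convex bodies of constant width in high dimensions}

In high dimensions we follow Schramm's scheme \cite{schr} of random directions, with a better estimate for the probability of illuminating a point. The resulting bound applies to Borsuk's problem as well. The bibliography of \cite{abpr} lists two sets of unpublished notes whose titles announce improvements for that problem. We have not seen them and they may overlap with the next theorem, so we claim no priority for it.

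\begin{theorem}\label{high}
For all sufficiently large $d$, every convex body of constant width in $\EE^d$ satisfies $X(\WW)\le I(\WW)\le1.18^d$.
\end{theorem}

\proof Cover ${\rm bd}\,\WW$ by at most $(4d)^d$ closed subsets of diameter at most $1/d$. Let $N$ be the union of the Gauss images over one of them. Then $n\cdot n'\ge\theta:=\frac12-\frac2d$ for all $n,n'\in N$. The function $\phi(z)=\min_{n\in N}n\cdot z$ is concave and $1$-Lipschitz, and $\nabla\phi\in N$ almost everywhere. We show that the cone $\{\phi>0\}$ has standard Gaussian measure $p\ge e^{-(0.3309+o(1))d/2}$. Then, with positive probability, $O(p^{-1}d\log d)$ random directions illuminate all pieces. Since $0.3309<2\log1.18$, this proves the theorem.

Let $\mu$ be the probability measure with density proportional to $e^{\lambda\phi}$ with respect to the standard Gaussian measure. Here $\lambda>0$ is chosen so that $\phi$ has mean $\log d$ under $\mu$. By the Brascamp--Lieb inequality the variance of $\phi$ is at most $1$, so $\mu\{\phi>0\}=1-o(1)$. Therefore $\log\frac1p\le(1+o(1))(H+\log2)$, where $H$ is the relative entropy of $\mu$ with respect to the Gaussian measure.

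We use F\"ollmer's process (see \cite{le}). This is a process
$$Z_t=B_t+\lambda\int_0^tn_s\,ds,\qquad n_t=\Ex[\nabla\phi(Z_1)\mid{\cal F}_t],\qquad 0\le t\le1,$$
adapted to the filtration ${\cal F}_t$ of a Brownian motion $B_t$, with the following properties. The law of $Z_1$ is $\mu$; given $Z_1$, the process is a Brownian bridge; and $H=\frac{\lambda^2}2\int_0^1f$, where $f(t)=\Ex\|n_t\|^2$. Note that $n_t\in{\rm conv}\,N$, so $\theta\le f\le1$. We may assume $\lambda\ge d^{1/4}$, since otherwise $H=o(d)$.

By homogeneity $n_1\cdot Z_1=\phi(Z_1)$. The bridge property then gives $\Ex\,n_1\cdot Z_t=t\log d$, that is,
$$\Ex\,n_1\cdot B_t=t\log d-\lambda\int_0^tf.$$
Write the first Wiener chaos component of $n_1$ as $\int_0^1A_s\,dB_s$ with deterministic matrices $A_s$. Then $\tr A_t=\log d-\lambda f(t)$. The first chaos component of $n_t$ has squared $L^2$-norm $V(t)=\int_0^t\tr(A_sA_s^T)\,ds$, and so $V'\ge(1-o(1))\lambda^2f^2/d$. Thus
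$$H\le(1+o(1))\frac d2\int_0^1\frac{V'}f.$$

Let $\tilde n_t$ be the copy of $n_t$ driven by a Brownian motion having correlation $-\rho\in[-1,0]$ with $B$. The $k$-th chaos enters $\Ex\,n_t\cdot\tilde n_t$ with the factor $(-\rho)^k$. Hence
$$\theta\le\Ex\,n_t\cdot\tilde n_t\le f(0)-\rho V(t)+\rho^2\big(f(t)-f(0)-V(t)\big).$$
Divide $f$ and $V$ by $2\theta$. This leaves $V'/f$ unchanged, so we may take $\theta=\frac12$ and $f\le1+o(1)$.

Write $f(0)=\frac12+a^2$. If $a=0$, then $V=0$ and we are done, so let $a>0$. We always have $f\ge\frac12+a^2+V$. The choice $\rho=1$ gives $f\ge\frac12+2V$. If $V\ge2a^2$, the choice $\rho=2a^2/V$ gives $f\ge\frac12+(a+\frac V{2a})^2$. Use these three bounds on $[0,a^2]$, on $[a^2,2a^2]$ and beyond $2a^2$, respectively, and integrate $dV/f$ until the bound reaches $1$. For $b=\sqrt8\,a\le1$ we get $\int_0^1V'/f\le J(b)+o(1)$, where
$$J(b)=\frac12\log\Big((1+b^2)\Big(1+\frac{b^2}2\Big)\Big)-\log\Big(1+\frac{b^2}4\Big)+b\Big(\frac\pi4-\arctan b\Big).$$
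For $b>1$ the first two bounds give at most $J(1)+o(1)$. Finally,
$$J'(b)=\frac\pi4-\arctan b-\frac{b^3}{(2+b^2)(4+b^2)}$$
is decreasing on $[0,1]$. Since $J(0.9)<0.32961$ and $-0.0014<J'(0.9)<0$, we have $J<0.3309$ on $[0,1]$.
\kkk

We have not determined the largest X-ray number in dimensions $5$ and $6$. The proof for $d=4$ uses that Gauss images of measure zero can defeat an orthonormal basis only in a borderline way, and this is no longer true for $d\ge5$. By \cite{abp} the equality $X(\WW)=d$ fails in high dimensions, but we expect it to hold in the whole range considered by Bezdek and Kiss.

\begin{con}
If $\WW$ is a convex body of constant width in $\EE^d$ with $d=5$ or $d=6$, then $X(\WW)=d$.
\end{con}

\end{document}
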